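\documentclass{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newcommand{\bbf}{\mathbb{F}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\bbe}{\mathbb{E}}
\newcommand{\bbp}{\mathbb{P}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\spn}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}
\title{An inverse theorem for the large spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the additive structure of large Fourier spectra in any finite abelian group. The $\eta$-large spectrum of a function of density $\alpha$ is covered by sets $\spn{\Lambda_i}+X_i$, where each $\Lambda_i$ has size polylogarithmic in $1/\alpha\eta$ and $\sum_i\abs{X_i}^{1/2}\ll_\epsilon\eta^{-1-\epsilon}\log^{3/2}(2/\alpha)$. Conversely, every union of this shape lies in a large spectrum with comparable parameters. In particular, up to logarithms, the whole spectrum lies in $\eta^{-2-\epsilon}$ translates of one set of dimension $\eta^{-1-\epsilon}$, and both exponents are optimal. The proof rests on an inverse theorem with sharp exponent for additive energies of every order.
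\end{abstract}
\maketitle

\section{Introduction}
Which sets of characters can be the large Fourier coefficients of a dense function? Let $G$ be a finite abelian group and let $f:G\to\bbc$ be non-zero. Its density is $\alpha=\norm{f}_1/\abs{G}\norm{f}_\infty$ and its large spectrum is
\[\Delta_\eta(f)=\{\gamma\in\Gh:\abs{\widehat f(\gamma)}\geq\eta\norm{f}_1\}.\]
For a finite list $\Lambda$ of characters, $\spn{\Lambda}$ is the set of their combinations with coefficients in $\{-1,0,1\}$. We write $\LL(\delta)=2+\log(1/\delta)$. Our main result is the following.

\begin{theorem}\label{main}
For every $\epsilon>0$ there is $C=C(\epsilon)$ with the following property. If $f:G\to\bbc$ has density $\alpha$ and $0<\eta\leq1$ then
\[\Delta_\eta(f)\subset\bigcup_i\big(\spn{\Lambda_i}+X_i\big)\]
for some lists $\Lambda_i$ and sets $X_i\subset\Gh$ satisfying
\[\abs{\Lambda_i}\leq\LL(\alpha\eta)^C\qquad\text{and}\qquad\sum_i\abs{X_i}^{1/2}\ll_\epsilon\eta^{-1-\epsilon}\LL(\alpha)^{3/2}.\]
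\end{theorem}

This is all the structure there is, since the theorem has a converse.

\begin{theorem}\label{converse}
Let $d,K\geq1$. If $\abs{\Lambda_i}\leq d$ for all $i$ and $\sum_i\abs{X_i}^{1/2}\leq K$ then $\bigcup_i(\spn{\Lambda_i}+X_i)\subset\Delta_{1/2K}(f)$ for some $f:G\to\bbc$ whose density satisfies $\LL(\alpha)\ll d\log 2d+\log 2K$.
\end{theorem}

The two theorems characterise the subsets of large spectra, up to a factor $\eta^{\epsilon}\LL(\alpha)^{-3/2}$ in the threshold and a polynomial change in $\LL(\alpha\eta)$. The extreme cases are an arbitrary set of $\eta^{-2}$ characters and a union of $\eta^{-1}$ unrelated sets of small dimension.

Structural results on the large spectrum have driven much of the work on Freiman's theorem and Roth's theorem. The table compares the classical ones with a consequence of Theorem~\ref{main}. Each row says that the given proportion of $\Delta_\eta(f)$ lies in one set $\spn{\Lambda}+X$. We omit constants and put $L=\LL(\alpha)$.

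\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
 & proportion & $\abs{\Lambda}$ & $\abs{X}$\\
\hline
Parseval's identity & $1$ & $0$ & $\eta^{-2}\alpha^{-1}$\\
\hline
Chang \cite{Ch} & $1$ & $\eta^{-2}L$ & $1$\\
\hline
Bloom \cite{Bl} & $\eta$ & $\eta^{-1}L$ & $1$\\
\hline
Corollary~\ref{single} & $1$ & $\eta^{-1-\epsilon}L^{O_\epsilon(1)}$ & $\eta^{-2-\epsilon}L^3$\\
\hline
\end{tabular}
\end{center}

\begin{corollary}\label{single}
If $f$ has density $\alpha$ then $\Delta_\eta(f)\subset\spn{\Lambda}+X$, where
\[\abs{\Lambda}\ll_\epsilon\eta^{-1-\epsilon}\LL(\alpha)^{O_\epsilon(1)}\qquad\text{and}\qquad\abs{X}\ll_\epsilon\eta^{-2-\epsilon}\LL(\alpha)^3.\]
\end{corollary}

Thus, at the dimension where Bloom's lemma captures a proportion $\eta$ of the spectrum, the entire spectrum has already collapsed to about $\eta^{-2}$ classes. Adjoining $X$ to $\Lambda$ gives the exponent in Chang's lemma, and adjoining the most popular $\eta^{-1}$ elements of $X$ gives the exponents in Bloom's. The losses in our bounds matter when $\eta^{-1}$ is a small power of $L$. They are negligible when $\eta$ is a power of $\alpha$, which is the critical range in \cite{BaKa,Bl,BlSi}.

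Green \cite{Gr} showed that Chang's bound is sharp. Lee \cite{Le} gave an entropy proof of the lemmas of Chang and Bloom, and Carenini and Franchi \cite{CaFr} recently strengthened Chang's conclusion at the same dimension. The closest precedent for the shape of Theorem~\ref{main} is in the work of Bateman and Katz \cite{BaKa}, extended to general groups by Bloom and Sisask \cite{BlSi}. They find sumsets of a structured set and an arbitrary set inside a spectrum, under the hypothesis that it is additively non-smoothing. Theorem~\ref{main} needs no such hypothesis. We do not obtain a new bound for Roth's theorem itself, where the best estimate is Raghavan's refinement \cite{Ra} of the theorem of Kelley and Meka \cite{KeMe}.

As in \cite{BaKa,Bl}, the main thing we use about a spectrum is Shkredov's observation \cite{Sh} that its subsets have large higher additive energy. The new ingredient is an inverse theorem for these energies, which can be stated as an inequality for trigonometric polynomials.

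\begin{theorem}\label{lambdap}
For every $\epsilon>0$ there is $C=C(\epsilon)$ with the following property. For any non-empty $\Delta\subset\Gh$, coefficients $a_\gamma\in\bbc$ and $p\geq2$ there is $\Lambda$ with $\abs{\Lambda}\leq(p\log3\abs{\Delta})^C$ such that
\[\Big(\bbe_{x\in G}\Big\lvert\sum_{\gamma\in\Delta}a_\gamma\gamma(x)\Big\rvert^p\Big)^{1/p}\ll_\epsilon\abs{\Delta}^{\epsilon}\Big(\sum_{\substack{\gamma,\gamma'\in\Delta\\ \gamma-\gamma'\in\spn{\Lambda}}}\abs{a_\gamma}\abs{a_{\gamma'}}\Big)^{1/2}.\]
\end{theorem}

The inequalities of Rudin \cite{Ru} and Bonami \cite{Bo} bound an $L^p$ norm by an $L^2$ norm when the frequencies are independent or of low degree. Theorem~\ref{lambdap} gives such a bound for every set of frequencies, once frequencies which agree modulo a set of small dimension have been merged. It is related to results of Cohen and Zakharov \cite{CoZa} and Park \cite{Pa} on moderate doubling in $\bbf_2^n$, which concern two summands. The same argument describes popular differences.

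\begin{corollary}\label{popular}
Let $S,T$ be non-empty subsets of a finite abelian group, let $0<\eta\leq1$ and put $L=\log(3\abs{S}\abs{T})$. The set of $x$ with $\abs{(S+x)\cap T}\geq\eta(\abs{S}\abs{T})^{1/2}$ is covered by sets $\spn{\Lambda_i}+X_i$ with $\abs{\Lambda_i}\leq(2L)^{O_\epsilon(1)}$ and $\sum_i\abs{X_i}^{1/2}\ll_\epsilon\eta^{-1-\epsilon}L^{3/2}$.
\end{corollary}

Our proof studies the Shannon entropy of a long random additive relation. It uses Chang's lemma, but no almost-periodicity and no form of Freiman's theorem. The use of entropy increments along a random walk goes back to Kaimanovich and Vershik \cite{KaVe}, and the idea of minimising a penalised entropy functional is borrowed from Gowers, Green, Manners and Tao \cite{GGMT}.

\section{Notation and definitions}
We write $\Gh$ additively and put $N=\abs{G}$. Norms on $G$ use the counting measure, $\bbe_x$ is the average over $G$, and $\widehat f(\gamma)=\sum_xf(x)\gamma(x)$. A list $\Lambda$ may contain repetitions and $\abs{\Lambda}$ is its length. Hence $\spn{\Lambda}+\spn{\Lambda'}$ is the span of a list of length $\abs{\Lambda}+\abs{\Lambda'}$. We use Chang's lemma in the following form.

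\begin{lemma}[Chang]\label{chang}
If $f$ has density $\alpha$ then $\Delta_\eta(f)\subset\spn{\Lambda}$ for some $\Lambda$ with $\abs{\Lambda}\ll\eta^{-2}\LL(\alpha)$.
\end{lemma}
Indeed, let $\Lambda$ be a maximal dissociated subset of $\Delta_\eta(f)$. The inequalities of H\"older and Rudin give $\eta\abs{\Lambda}\ll\alpha^{-1/p}(p\abs{\Lambda})^{1/2}$ for $p\geq2$, and one takes $p=\LL(\alpha)$.

From now on a \emph{measure} is a probability measure on $\Gh$ or on a power of $\Gh$. For a measure $\nu$ on $\Gh$ we put $\widehat\nu(x)=\sum_\gamma\nu(\gamma)\gamma(x)$. We write $\nu_B$ for $\nu$ conditioned on $B$, and $\gamma+\nu$ for the translate of $\nu$ by $\gamma$. The additive energy is
\[E_{2m}(\nu)=\sum_z\nu^{*m}(z)^2=\bbe_x\abs{\widehat\nu(x)}^{2m},\]
so $E_{2m}(\nu)^{1/2m}$ is non-decreasing in $m$ and at most $1$. The \emph{random relation of length $n$} for $\nu$ is a tuple $(\Gamma_1,\ldots,\Gamma_n,\Gamma_1',\ldots,\Gamma_n')$ with law $\nu^{\otimes2n}$ conditioned on
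\[\Gamma_1+\cdots+\Gamma_n=\Gamma_1'+\cdots+\Gamma_n'.\]
Its law is invariant under permutations of $\Gamma_1,\ldots,\Gamma_n$.

Entropy, mutual information and relative entropy are denoted by $\HH$, $\II$ and $\DD(P\|Q)=\sum P\log(P/Q)$, with natural logarithms. A random variable inside $\DD$ stands for its law, and $\DD(X\mid Y\,\|\,Q)$ is the average of $\DD(\,\cdot\,\|Q)$ over the conditional laws of $X$ given $Y$. We use the chain rule and the data processing inequality freely, along with the identity
\begin{equation}\label{ref}\DD(X\mid Y\,\|\,Q)=\DD(X\|Q)+\II(X;Y).\end{equation}
If $Y$ and $Y'$ are conditionally independent given $X$ then
\begin{equation}\label{sub}\II(X;Y,Y')\leq\II(X;Y)+\II(X;Y').\end{equation}
We also need four standard inequalities. Let $X$ have law $P$, let $Q,Q'$ be measures, let $\rho\geq0$, and let $\mathcal E$ be a set with $P(\mathcal E)>0$. Then
\begin{align}
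\HH(X)+\bbe\log\rho(X)&\leq\log\sum_z\rho(z),\label{gibbs}\\
\bbe\log_+\frac{P(X)}{Q(X)}&\leq\DD(P\|Q)+1,\label{plus}\\
\log\frac1{Q(\mathcal E)}&\leq\frac{\DD(P\|Q)+\log2}{P(\mathcal E)},\label{event}\\
-2\log\sum_z\sqrt{Q(z)Q'(z)}&\leq\DD(P\|Q)+\DD(P\|Q').\label{aff}
\end{align}
The first and last follow from Jensen's inequality, the second from $t\log(1/t)\leq1$, and the third from data processing.

\section{Additive energy}
Our aim is to show that if $E_{2m}(\nu)\geq e^{-2m\ell}$ then two independent samples from $\nu$ agree modulo a small span with probability about $e^{-2\ell}$. We begin with a criterion for large energy.

\begin{lemma}\label{overlap}
Let $m\geq1$ be an integer and let $\mu,\mu'$ be measures on $\Gh$, each supported on at most $e^m$ points. For every measure $\nu$ on $\Gh$,
\[\sum_\gamma\nu(\gamma)\sum_y\sqrt{\mu(y)\mu'(y+\gamma)}\leq e^{1/2}E_{2m}(\nu)^{1/2m}.\]
\end{lemma}
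\begin{proof}
Put $\psi(x)=\sum_y\mu(y)^{1/2}y(x)$ and define $\psi'$ from $\mu'$ in the same way. The left side is $\bbe_x\widehat\nu(x)\psi(x)\overline{\psi'(x)}$. By Parseval's identity and the Cauchy--Schwarz inequality, $\bbe_x\abs{\psi\psi'}\leq1$ and $\abs{\psi\psi'}\leq e^m$. Now apply H\"older's inequality with exponent $2m$.
\end{proof}

The next lemma says that, at a suitable length, the partial sums of a random relation have entropy at most about $2\ell$ per term. The bound improves if the terms are far from being distributed according to $\nu$.

\begin{lemma}\label{relation}
Suppose that $E_{2m}(\nu)\geq e^{-2m\ell}$ and let $Q\geq1$ be an integer. There is a multiple $n\ll_Qm$ of $Q$ such that the random relation of length $n$ satisfies
\[\HH(S_i)+2D_i\leq2\ell(i+n/Q)\qquad(1\leq i\leq n),\]
where $S_i=\Gamma_1+\cdots+\Gamma_i$ and $D_i=\DD((\Gamma_1,\ldots,\Gamma_i)\|\nu^{\otimes i})$.
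\end{lemma}
\begin{proof}
Write $E_{2r}(\nu)=e^{-2rw(r)}$. Then $w$ is non-increasing and $0\leq w(r)\leq\ell$ for $r\geq m$. Hence $w(n)-w(2n)\leq\ell/2Q$ for some $n=2^smQ$ with $0\leq s<2Q$.

The law of $(\Gamma_1,\ldots,\Gamma_i)$ has density $\rho(\gamma_1+\cdots+\gamma_i)$ with respect to $\nu^{\otimes i}$, where
\[\rho(z)=E_{2n}(\nu)^{-1}\sum_y\nu^{*(n-i)}(y)\nu^{*n}(y+z).\]
Thus $D_i=\bbe\log\rho(S_i)$, and $\sum_z\rho(z)^2=E_{2(2n-i)}(\nu)/E_{2n}(\nu)^2$ by Parseval's identity. Applying \eqref{gibbs} to $\rho^2$ gives
\begin{align*}
\HH(S_i)+2D_i&\leq4nw(n)-(4n-2i)w(2n-i)\\
&\leq2iw(2n)+4n\big(w(n)-w(2n)\big),
\end{align*}
which is at most $2i\ell+2n\ell/Q$.
\end{proof}

We use this lemma twice. First, revealing all but a short block of the relation produces a measure for which $\ell$ is halved. Iterating this gives an inverse theorem with a poor exponent.

\begin{lemma}\label{crude}
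There is an absolute constant $C_0$ such that, if $\ell\geq2$ and $E_{2m}(\nu)\geq e^{-2m\ell}$, then $\nu(\spn{\Lambda})\geq e^{-C_0\ell}$ for some $\Lambda$ with $\abs{\Lambda}\leq m\ell^{C_0}$.
\end{lemma}
\begin{proof}
Suppose first that $\ell\leq6$. The function $F=\abs{\widehat\nu}^{2m-2}$ has density at least $e^{-12m}$, and
\[\sum_{\gamma,\gamma'}\nu(\gamma)\nu(\gamma')\frac{\widehat F(\gamma-\gamma')}{\norm{F}_1}=\frac{E_{2m}(\nu)}{E_{2m-2}(\nu)}\geq E_{2m}(\nu)^{1/m}\geq e^{-12}.\]
So, with $c=e^{-12}/2$, some translate $\gamma'+\Delta_c(F)$ has $\nu$-measure at least $c$. We apply Lemma~\ref{chang} to $F$ and adjoin $\gamma'$ to the resulting list.

Now let $\ell>6$, and assume inductively that the lemma holds for $\ell/2$. Apply Lemma~\ref{relation} with $Q=2^{256}$. Put
\[R_k=(\Gamma_{k+1},\ldots,\Gamma_n,\Gamma_1',\ldots,\Gamma_n'),\qquad e_k=\DD(\Gamma_k\mid R_k\,\|\,\nu),\qquad a(i)=\frac1i\sum_{k\leq i}e_k.\]
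By symmetry $e_k=\DD(\Gamma_1\mid R_k\,\|\,\nu)$, so $e_k$ is non-increasing. Given $R_i$, the law of $(\Gamma_1,\ldots,\Gamma_i)$ is $\nu^{\otimes i}$ conditioned on the value of its sum. The chain rule therefore gives
\[ia(i)=\bbe\log\frac1{\nu^{*i}(S_i)}=\HH(S_i)+D_i,\]
and so $a(n/Q)\leq4\ell$. Choose $i=2^sn/Q$ with $0\leq s<256$ and $a(i)-a(2i)\leq\ell/64$. Since $e_i$ is at least the mean of $e_{i+1},\ldots,e_{2i}$, which is $2a(2i)-a(i)$, we have
\[a(i)-e_i\leq\ell/32\qquad\text{and}\qquad e_i\leq4\ell.\]

For a given value of $R_i$, let $P$ be the conditional law of $(\Gamma_1,\ldots,\Gamma_i)$ and let $\lambda$ be its common marginal. The averages of $\DD(\lambda\|\nu)$ and $\DD(P\|\lambda^{\otimes i})$ are $e_i$ and $i(a(i)-e_i)$. We can therefore fix a value of $R_i$ for which $\DD(\lambda\|\nu)+128\DD(P\|\lambda^{\otimes i})/i\leq8\ell$. In particular
\[\DD(\lambda\|\nu)\leq8\ell\qquad\text{and}\qquad\DD(P\|\lambda^{\otimes i})\leq i\ell/16.\]
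Let $B=\{\gamma:\lambda(\gamma)\leq e^{36\ell}\nu(\gamma)\}$. By \eqref{plus} and Markov's inequality, $\lambda(B)\geq3/4$. Under $P$ the coordinates have a fixed sum $z$, and with probability at least $1/2$ at least $k=\lceil i/2\rceil$ of them lie in $B$. By \eqref{event}, the $\lambda^{\otimes i}$-probability that the sum is $z$ and at least $k$ coordinates lie in $B$ is at least $e^{-i\ell/8}/4$.

Condition on the set of coordinates lying in $B$, and on the values of all coordinates except the first $k$ of these. We find $z'$ with $\lambda_B^{*k}(z')\geq e^{-i\ell/8}/4$. Hence
\[E_{2k}(\lambda_B)\geq e^{-k\ell/2}/16\geq e^{-2k(\ell/2)}.\]
By induction $\lambda_B(\spn{\Lambda})\geq e^{-C_0\ell/2}$ for some $\Lambda$ with $\abs{\Lambda}\leq k(\ell/2)^{C_0}$. Since $k\ll m$ and $\nu\geq\frac34e^{-36\ell}\lambda_B$, this closes the induction if $C_0$ is large enough.
\end{proof}

For the second use we reveal only a few terms of the relation, after which the next terms are nearly independent. This is the conditioning device known as correlation rounding (see \cite{RaTa}). The factor $2$ in front of the relative entropy below is what ultimately produces the square roots in Theorem~\ref{main}.

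\begin{lemma}\label{block}
For $0<\tau\leq1/2$ there is an integer $C_1=C_1(\tau)$ with the following property. If $E_{2m}(\nu)\geq e^{-2m\ell}$ then there are exchangeable random variables $Z_1,\ldots,Z_j$ in $\Gh$, with $1\leq j\leq C_1m$, such that
\[\II(Z_1;Z_2,\ldots,Z_j)\leq\tau\ell\qquad\text{and}\qquad\frac{\HH(Z_1+\cdots+Z_j)}j+2\DD(Z_1\|\nu)\leq(2+\tau)\ell.\]
\end{lemma}
\begin{proof}
Let $q=\lceil16\tau^{-2}\rceil$ and apply Lemma~\ref{relation} with $Q=q^{q+2}$. Then
\begin{equation}\label{blockeq}\HH(S_i)+2D_i\leq2(1+1/q)i\ell\qquad(nq^{-q-1}\leq i\leq n).\end{equation}
The numbers $d_k=D_{k+1}-D_k=\DD(\Gamma_{k+1}\mid\Gamma_1,\ldots,\Gamma_k\,\|\,\nu)$ are non-negative and, by symmetry, non-decreasing. By \eqref{blockeq}, $d_{n/q}\leq(q/n)D_{2n/q}\leq3\ell$. So there is $i=nq^{-t}$ with $1\leq t\leq q$ such that $d_i-d_a\leq3\ell/q$, where $a=i/q$.

Put $j=i-a$, $Z_k=\Gamma_{a+k}$ and $\sigma=(\Gamma_1,\ldots,\Gamma_a)$. Then
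\[\II(Z_1;Z_2,\ldots,Z_j\mid\sigma)=d_{i-1}-d_a\leq3\ell/q.\]
Also $\HH(Z_1+\cdots+Z_j\mid\sigma)\leq\HH(S_i)$ and $\DD(Z_1\mid\sigma\,\|\,\nu)=d_a\leq D_i/j$. By \eqref{blockeq} we can condition on a value of $\sigma$ for which
\[\frac{\HH(Z_1+\cdots+Z_j)}j+2\DD(Z_1\|\nu)+q^{1/2}\,\II(Z_1;Z_2,\ldots,Z_j)\leq\Big(\frac{2(q+1)}{q-1}+\frac3{q^{1/2}}\Big)\ell.\]
The right side is at most $(2+\tau)\ell$, and both claims follow.
\end{proof}

We come to the main theorem of the section. The idea is to encode a sample from $\nu$ by adding noise which is nearly independent of it, in a way that reveals as little as possible. Lemma~\ref{block} shows that about $2\ell$ units of information need be revealed. If the encoding is nearly optimal then adding many encodings together can hide little more. This forces the difference of two samples with the same encoding to have very large energy, and for such a difference the poor exponent in Lemma~\ref{crude} is harmless.

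\begin{theorem}\label{energy}
For every $\epsilon>0$ there is $C=C(\epsilon)$ with the following property. Let $\nu$ be a measure on $\Gh$ with support $\Delta$, and put $H=\log3\abs{\Delta}$. If $E_{2m}(\nu)\geq e^{-2m\ell}$ then there is $\Lambda$ with $\abs{\Lambda}\leq(2mH)^C$ and
\[\sum_{\gamma-\gamma'\in\spn{\Lambda}}\nu(\gamma)\nu(\gamma')\gg_\epsilon e^{-(2+\epsilon)\ell}.\]
\end{theorem}
\begin{proof}
We may assume that $\epsilon\leq1/50$, and it suffices to obtain the exponent $2+O(\epsilon)$ with an absolute implied constant. If $\ell\geq H$ then the empty list works. Increasing $\ell$ preserves the hypothesis, so we may assume that $\ell_0\leq\ell\leq H+\ell_0$, where $\ell_0$ is sufficiently large in terms of $\epsilon$. Put
\[A=\epsilon^{-2},\qquad\tau=\epsilon^4,\qquad C_1=C_1(\tau).\]

\emph{Step 1: an extremal encoding.} An \emph{encoding of size $M$} consists of a non-empty set $B\subset\Delta$, measures $\mu,\mu'$ on $\Gh$ each supported on at most $e^M$ points, measures $P_\gamma$ on $\Gh$ for $\gamma\in B$, and numbers $\delta,\theta\geq0$, such that
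\[\DD(P_\gamma\|\mu)\leq\delta\qquad\text{and}\qquad\DD(\gamma+P_\gamma\|\mu')\leq\theta\qquad(\gamma\in B).\]
Its \emph{cost} is $(2-\epsilon)\kappa+\theta+A\delta$, where $\kappa=\log(1/\nu(B))$. Let $\Phi(M)\geq0$ be the infimum of the costs of encodings of size $M$. It is non-increasing in $M$.

Let $\Gamma\in\Delta$ and $X\in\Gh$ be random variables such that $X$ and $\Gamma+X$ each take at most $e^M$ values, and put
\[\Psi(\Gamma,X)=(2-\epsilon)\DD(\Gamma\|\nu)+\II(\Gamma;\Gamma+X)+A\II(\Gamma;X).\]
We claim that
\begin{equation}\label{flatten}\Phi(M)\leq\Psi(\Gamma,X)+\tau\ell\qquad\text{whenever }\Psi(\Gamma,X)\leq10\ell.\end{equation}
Let $\mu$ and $\mu'$ be the laws of $X$ and $\Gamma+X$, and let $P_\gamma$ be the law of $X$ given $\Gamma=\gamma$. Partition the range of $\Gamma$ into classes $B_t$ according to the value of
\[t(\gamma)=\big(\lceil\DD(P_\gamma\|\mu)\rceil,\ \lceil\DD(\gamma+P_\gamma\|\mu')\rceil\big).\]
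Each class gives an encoding with $(\delta,\theta)=t$. The coordinates of $t(\Gamma)$ have means at most $\II(\Gamma;X)+1$ and $\II(\Gamma;\Gamma+X)+1$. A non-negative integer variable of mean $u$ has entropy at most $1+\log(1+u)$, so $\HH(t(\Gamma))\ll\log\ell$. By data processing,
\[\bbe\log\frac1{\nu(B_{t(\Gamma)})}\leq\DD(\Gamma\|\nu)+\HH(t(\Gamma)).\]
The expected cost of the class containing $\Gamma$ is therefore at most $\Psi(\Gamma,X)+A+O(\log\ell)$, which proves \eqref{flatten}.

Apply Lemma~\ref{block} to $\nu$, obtaining $Z_1,\ldots,Z_j$. By telescoping there is $k$ such that $\Gamma=Z_k$ and $X=Z_1+\cdots+Z_{k-1}$ satisfy
\[\HH(\Gamma+X)-\HH(X)\leq\HH(Z_1+\cdots+Z_j)/j.\]
We have $\II(\Gamma;X)\leq\tau\ell$ and
\begin{equation}\label{incr}\II(\Gamma;\Gamma+X)=\HH(\Gamma+X)-\HH(X)+\II(\Gamma;X).\end{equation}
Hence $\Psi(\Gamma,X)\leq(2+2\tau+A\tau)\ell$, and so $\Phi(M_0)\leq(2+3\tau+A\tau)\ell$ with $M_0=\lceil C_1mH\rceil$.

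Define $M_{s+1}=C_1M_s^2$. Since $\Phi(M_0)\leq3\ell$, there is $s\leq3/\tau$ with $\Phi(M_s)-\Phi(M_{s+1})\leq\tau\ell$. Put $M=M_s$, so that $M\leq(2mH)^{O_\epsilon(1)}$. For the rest of the proof we fix an encoding of size $M$ with cost at most $\Phi(M)+\tau\ell$. It satisfies
\begin{equation}\label{minimal}(2-\epsilon)\kappa+\theta+A\delta\leq\min\big((2+\epsilon)\ell,\ \Phi(C_1M^2)+2\tau\ell\big).\end{equation}
In particular $\kappa\leq2\ell$, and
\begin{equation}\label{params}2\kappa+\theta\leq(2+3\epsilon)\ell,\qquad\theta+\delta\leq3\ell,\qquad\delta\leq3\epsilon^2\ell.\end{equation}

\emph{Step 2: the encodings nearly determine a long sum.} By \eqref{aff},
\[\sum_y\sqrt{\mu(y)\mu'(y+\gamma)}\geq e^{-(\theta+\delta)/2}\qquad(\gamma\in B).\]
Lemma~\ref{overlap} gives $E_{2M}(\nu_B)\geq e^{-2M\ell'}$, where $\ell'=(\theta+\delta)/2+1\leq2\ell$. We apply Lemma~\ref{block} again, this time to $\nu_B$, and from now on $Z_1,\ldots,Z_j$ denote the resulting variables. They lie in $B$, and $j\leq C_1M$. Writing $S=Z_1+\cdots+Z_j$ and $\kappa'=\DD(Z_1\|\nu_B)$, we have
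\begin{equation}\label{column}\II(Z_1;Z_2,\ldots,Z_j)\leq2\tau\ell\qquad\text{and}\qquad\HH(S)/j\leq\theta+\delta-2\kappa'+3\tau\ell.\end{equation}

Given $\mathbf Z=(Z_1,\ldots,Z_j)$, sample $X_g$ from $P_{Z_g}$ independently for $1\leq g\leq j$. Put
\[U_g=Z_g+X_g,\qquad\mathbf U=(U_1,\ldots,U_j),\qquad W=U_1+\cdots+U_j.\]
By \eqref{ref} we have $\II(Z_g;X_g)\leq\delta$ and $\II(Z_g;U_g)\leq\theta$. Given $Z_1$, the variable $X_1$ is independent of $(U_2,\ldots,U_j)$. So \eqref{sub}, \eqref{column} and data processing give
\[\II(Z_1;W-Z_1)\leq\delta+2\tau\ell\qquad\text{and}\qquad\II(Z_1;W)\leq\theta+2\tau\ell.\]
Also $\DD(Z_1\|\nu)=\kappa+\kappa'$, and $2\kappa'\leq4\ell$ by \eqref{column}. It follows that $\Psi(Z_1,W-Z_1)\leq10\ell$. Both $W$ and $W-Z_1$ take at most $e^{jM}$ values, and $jM\leq C_1M^2$. Comparing \eqref{flatten} for the pair $(Z_1,W-Z_1)$ with \eqref{minimal}, we obtain
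\begin{equation}\label{lower}\II(Z_1;W)\geq\theta-(2-\epsilon)\kappa'-5A\tau\ell.\end{equation}

By \eqref{column} and exchangeability, $\HH(\mathbf Z)\geq j\HH(Z_1)-2j\tau\ell$, while $\HH(\mathbf Z\mid W)\leq j\HH(Z_1\mid W)$. Therefore
\[\II(\mathbf Z;W)\geq j\II(Z_1;W)-2j\tau\ell.\]
On the other hand, by \eqref{ref} and data processing,
\[\II(\mathbf Z;W\mid S)\leq\II(\mathbf Z;W-S)\leq\DD(X_1+\cdots+X_j\mid\mathbf Z\,\|\,\mu^{*j})\leq j\delta.\]
Subtracting, $\II(S;W)\geq j(\II(Z_1;W)-\delta-2\tau\ell)$. Now $\HH(S\mid\mathbf U)\leq\HH(S)-\II(S;W)$, so \eqref{column}, \eqref{lower} and \eqref{params} yield
\begin{equation}\label{key}\frac{\HH(S\mid\mathbf U)}j+\epsilon\kappa'\leq2\delta+10A\tau\ell\leq16\epsilon^2\ell.\end{equation}
Both terms on the left are non-negative. In particular $\kappa'\leq16\epsilon\ell$.

\emph{Step 3: isolating one term.} By \eqref{key} and telescoping there is $g$ such that $Z=Z_g$ and $Y=Z_1+\cdots+Z_{g-1}$ satisfy
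\[\HH(Y+Z\mid\mathbf U)-\HH(Y\mid\mathbf U)\leq16\epsilon^2\ell.\]
Split $\mathbf U$ into $V=U_g$ and $\Omega=(U_h)_{h\neq g}$. Given $Z$, the variable $V$ is independent of $(Y,\Omega)$. Hence, by \eqref{column},
\begin{equation}\label{first}\II(Z,V;Y\mid\Omega)=\II(Z;Y\mid\Omega)\leq\II(Z;Y,\Omega)\leq2\tau\ell.\end{equation}
This also bounds $\II(Z;Y\mid V,\Omega)$, so the conditional form of \eqref{incr} gives
\begin{equation}\label{second}\II(Z;Y+Z\mid V,\Omega)\leq16\epsilon^2\ell+2\tau\ell.\end{equation}
Let $\mu_\omega$ be the law of $Y$ given $\Omega=\omega$, and let $\mu'_{v,\omega}$ be the law of $Y+Z$ given $(V,\Omega)=(v,\omega)$. Define
\begin{gather*}
a(\gamma,v,\omega)=\sum_y\sqrt{\mu_\omega(y-\gamma)\mu'_{v,\omega}(y)},\\
b(\gamma,\omega)=\frac{\bbp(Z=\gamma\mid\omega)}{\nu_B(\gamma)},\qquad
c(\gamma,v,\omega)=\frac{\bbp(Z=\gamma\mid v,\omega)}{\nu_B(\gamma)}.
\end{gather*}
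We regard these as random variables by evaluating them at $(Z,V,\Omega)$. Note that $a\leq1$. Apply \eqref{aff} with $P$ the law of $Y+Z$ given $(Z,V,\Omega)$. By \eqref{first} and \eqref{second} this gives $\bbe\log(1/a)\leq10\epsilon^2\ell$. By \eqref{ref} and \eqref{sub},
\[\bbe\log b\leq\kappa'+2\tau\ell\qquad\text{and}\qquad\bbe\log c\leq\kappa'+\theta+2\tau\ell.\]
Using \eqref{plus}, we see that the non-negative variable
\[\iota=\log_+b+\log_+c+\epsilon^{-1}\log(1/a)\]
has mean at most $\theta+43\epsilon\ell$. Let $\mathcal E$ be the event that $\iota\leq\theta+44\epsilon\ell$. This threshold is at most $4\ell$, so Markov's inequality gives $\bbp(\mathcal E)\geq\epsilon/4$. On $\mathcal E$ we have
\begin{equation}\label{good}bc\leq T:=e^{\theta+44\epsilon\ell}\qquad\text{and}\qquad a\geq e^{-4\epsilon\ell}.\end{equation}

\emph{Step 4: two samples with the same encoding.} Fix $\omega$ with $\bbp(\mathcal E\mid\omega)\geq\epsilon/4$. The set $\mathcal V$ of those $v$ with $\bbp(\mathcal E\mid v,\omega)\geq\epsilon/8$ satisfies $\bbp(V\in\mathcal V\mid\omega)\geq\epsilon/8$. Sample $v$ from the law of $V$ given $\Omega=\omega$ and $V\in\mathcal V$. Then sample $\Gamma$ and $\Gamma'$ independently from the law of $Z$ given $(V,\Omega)=(v,\omega)$ and $\mathcal E$. We have
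\[\bbp(\Gamma=\gamma,\Gamma'=\gamma')\leq(8/\epsilon)^3\sum_v\bbp(v\mid\omega)\,\bbp(Z=\gamma\mid v,\omega)\,\bbp(Z=\gamma'\mid v,\omega),\]
where the sum is over those $v$ for which both $(\gamma,v,\omega)$ and $(\gamma',v,\omega)$ lie in $\mathcal E$. By symmetry we may suppose that $b(\gamma,\omega)\leq b(\gamma',\omega)$. By \eqref{good} the last factor is at most $T\nu_B(\gamma')/b(\gamma',\omega)$. The product of the other two factors sums over $v$ to at most $b(\gamma,\omega)\nu_B(\gamma)$. Hence
\begin{equation}\label{dominate}\bbp(\Gamma=\gamma,\Gamma'=\gamma')\leq(8/\epsilon)^3Te^{2\kappa}\nu(\gamma)\nu(\gamma').\end{equation}

For each fixed $v$, the Cauchy--Schwarz inequality and \eqref{good} give
\begin{align*}
\bbe\sum_y\sqrt{\mu_\omega(y-\Gamma)\mu_\omega(y-\Gamma')}&=\sum_y\Big(\bbe\sqrt{\mu_\omega(y-\Gamma)}\Big)^2\\
&\geq\big(\bbe\,a(\Gamma,v,\omega)\big)^2\geq e^{-8\epsilon\ell}.
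\end{align*}
The measure $\mu_\omega$ does not depend on $v$, and it is supported on at most $e^{m'}$ points, where $m'=\lceil jH\rceil$. We average over $v$ and apply Lemma~\ref{overlap}. This shows that the law $\chi$ of $\Gamma-\Gamma'$ satisfies $E_{2m'}(\chi)^{1/2m'}\geq e^{-9\epsilon\ell}$. By Lemma~\ref{crude} there is $\Lambda$ with
\[\abs{\Lambda}\leq m'\ell^{C_0}\leq(2mH)^{O_\epsilon(1)}\qquad\text{and}\qquad\bbp(\Gamma-\Gamma'\in\spn{\Lambda})\geq e^{-9C_0\epsilon\ell}.\]
Finally, \eqref{dominate} and \eqref{params} give
\[\sum_{\gamma-\gamma'\in\spn{\Lambda}}\nu(\gamma)\nu(\gamma')\geq(\epsilon/8)^3e^{-2\kappa-\theta-(44+9C_0)\epsilon\ell}\gg_\epsilon e^{-(2+O(\epsilon))\ell}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lambdap}]
We may assume that $\nu(\gamma)=\abs{a_\gamma}$ is a measure. Let $m=\lceil p/2\rceil$ and define $\ell$ by $E_{2m}(\nu)=e^{-2m\ell}$. Expanding the $2m$-th moment and using the triangle inequality shows that the left side of the required inequality is at most $e^{-\ell}$. Since $e^{-2\ell}\geq E_2(\nu)\geq\abs{\Delta}^{-1}$, we have $e^{\epsilon\ell}\leq\abs{\Delta}^{\epsilon}$. The result now follows from Theorem~\ref{energy}.
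\end{proof}

\section{Structure in spectra}
If every part of a set has large energy then Theorem~\ref{energy} can be applied repeatedly until the set is exhausted.

\begin{theorem}\label{cover}
Let $\Delta\subset\Gh$ be non-empty, let $H=\log3\abs{\Delta}$ and let $0<\eta\leq1$. Suppose that $E_{2m}(\nu)\geq\eta^{2m}$ for every measure $\nu$ supported in $\Delta$. Then $\Delta\subset\bigcup_i(\spn{\Lambda_i}+X_i)$, where
\[\abs{\Lambda_i}\leq(2mH)^{O_\epsilon(1)}\qquad\text{and}\qquad\sum_i\abs{X_i}^{1/2}\ll_\epsilon\eta^{-1-\epsilon}H^{3/2}.\]
\end{theorem}
\begin{proof}
Let $R\subset\Delta$ be non-empty, and apply Theorem~\ref{energy} to the uniform measure on $R$. We obtain $P=\spn{\Lambda}$, with $\abs{\Lambda}\leq(2mH)^{O_\epsilon(1)}$, such that
\[\sum_{\gamma\in R}\abs{R\cap(\gamma+P)}\gg_\epsilon\eta^{2+\epsilon}\abs{R}^2.\]
Each summand lies between $1$ and $\abs{\Delta}$. By dyadic pigeonholing there are $r\geq1$ and $R'\subset R$ such that $\abs{R\cap(\gamma+P)}\geq r$ for all $\gamma\in R'$ and
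\[r\abs{R'}\gg_\epsilon\eta^{2+\epsilon}\abs{R}^2/H.\]
Choose a maximal $X\subset R'$ for which the sets $x+P$ with $x\in X$ are disjoint. The set $X+P+P$ contains $R'$ by maximality, and it contains at least $r\abs{X}$ elements of $R$ by disjointness. Taking the geometric mean of these two bounds gives
\[\abs{R\cap(X+P+P)}\geq(r\abs{R'}\abs{X})^{1/2}\geq\rho\abs{X}^{1/2}\abs{R},\]
where $\rho\gg_\epsilon\eta^{1+\epsilon}H^{-1/2}$ does not depend on $R$. Note that $P+P$ is the span of a list of length $2\abs{\Lambda}$.

Starting from $R=\Delta$, we remove such sets until nothing remains. Let $X_1,\ldots,X_k$ be the sets used. At least one element is left before the last step, so
\[1\leq\abs{\Delta}\exp\Big(-\rho\sum_{i<k}\abs{X_i}^{1/2}\Big).\]
Also $\rho\abs{X_k}^{1/2}\leq1$. Hence $\sum_i\abs{X_i}^{1/2}\leq H/\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We may assume that $\Delta=\Delta_\eta(f)$ is non-empty. Parseval's identity gives $\abs{\Delta}\leq\eta^{-2}\alpha^{-1}$, so $H\ll\LL(\alpha\eta)$. The hypothesis of Theorem~\ref{cover} comes from Shkredov's bound \cite{Sh}, whose proof we recall. Let $\nu$ be supported in $\Delta$, and choose $c_\gamma$ of modulus $1$ with $c_\gamma\widehat f(\gamma)=\abs{\widehat f(\gamma)}$. By H\"older's inequality,
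\[\eta\norm{f}_1\leq\sum_xf(x)\sum_\gamma c_\gamma\nu(\gamma)\gamma(x)\leq\norm{f}_1^{1-1/2m}\norm{f}_\infty^{1/2m}\big(NE_{2m}(\nu)\big)^{1/2m}.\]
Thus $E_{2m}(\nu)\geq\alpha\eta^{2m}$, which is at least $(\eta/2)^{2m}$ when $m=\lceil\LL(\alpha)\rceil$. We apply Theorem~\ref{cover} with $\eta/2$ and $\epsilon/2$, and use $\LL(\alpha\eta)^{3/2}\ll_\epsilon\eta^{-\epsilon/2}\LL(\alpha)^{3/2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{single}]
Apply Theorem~\ref{main} with $\epsilon/2$, discard any empty $X_i$, and put $K=\sum_i\abs{X_i}^{1/2}$. There are at most $K$ indices $i$. Let $\Lambda$ be the concatenation of the $\Lambda_i$ and let $X=\bigcup_iX_i$. Then $\abs{\Lambda}\leq K\LL(\alpha\eta)^{O_\epsilon(1)}$ and $\abs{X}\leq K^2$, which gives the stated bounds.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{popular}]
Identify the ambient group with $\Gh$. The set in question lies in $T-S$, so it has at most $\abs{S}\abs{T}$ elements. Apply Lemma~\ref{overlap} with $m=\lceil L\rceil$, and with $\mu$ and $\mu'$ uniform on $S$ and $T$. It shows that $E_{2m}(\nu)\geq(\eta/2)^{2m}$ for every measure $\nu$ on this set, so Theorem~\ref{cover} applies.
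\end{proof}

\section{The converse}
\begin{proof}[Proof of Theorem~\ref{converse}]
We may assume that there is at least one index $i$ and that every $X_i$ is non-empty. Fix $i$. The $k$-fold sumset of $\spn{\Lambda_i}$ has at most $(2k+1)^d$ elements. So for some $k\ll d\log2d$ this sumset, which we call $Q_i$, satisfies $\abs{Q_i+\spn{\Lambda_i}}\leq4\abs{Q_i}$. Moreover $\log\abs{Q_i}\ll d\log2d$. Put $T_i=Q_i+\spn{\Lambda_i}+X_i$, so that $\abs{T_i}\leq4\abs{Q_i}\abs{X_i}$, and define
\[f_i(x)=\frac1{\abs{Q_i}}\sum_{\beta\in Q_i}\beta(x)\sum_{\beta'\in T_i}\overline{\beta'(x)}.\]
Then $\widehat{f_i}(\gamma)=N\abs{(Q_i+\gamma)\cap T_i}/\abs{Q_i}$. This is non-negative everywhere and equals $N$ on $\spn{\Lambda_i}+X_i$. By the Cauchy--Schwarz inequality and Parseval's identity $\norm{f_i}_1\leq2N\abs{X_i}^{1/2}$, and trivially $\norm{f_i}_\infty\leq\abs{T_i}$.

Let $f=\sum_if_i$. Then $\widehat f\geq N$ on the union, $N\leq\norm{f}_1\leq2NK$ and $\norm{f}_\infty\leq4K^2\max_i\abs{Q_i}$. The theorem follows.
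\end{proof}

We finish with two examples in $\Gh=\bbf_2^n$, where spans are subspaces.

The first shows that neither exponent in Corollary~\ref{single} can be lowered while the other is kept. Let $K=2^k$. Let $\Delta$ be the union of $K$ subspaces of dimension $4k$ and of $K^2$ further vectors, all linearly independent of one another. By Theorem~\ref{converse}, $\Delta\subset\Delta_{1/4K}(f)$ for some $f$ with $\LL(\alpha)\ll k\log2k$. Suppose that $\Delta\subset\spn{\Lambda}+X$. If $\abs{\Lambda}\leq K$ then one of the subspaces has dimension at least $4k-1$ modulo $\spn{\Lambda}$, so $\abs{X}\geq K^4/2$. If $\abs{\Lambda}\leq K^2/2$ then the $K^2$ vectors occupy at least $K^2/2$ cosets of $\spn{\Lambda}$, so $\abs{X}\geq K^2/2$. This example also shows that the spans in Theorem~\ref{main} cannot all be taken equal.

The second shows that the exponent $C(\epsilon)$ in Theorem~\ref{main} must tend to infinity as $\epsilon\to0$. Suppose that the theorem holds for some $\epsilon$ and $C\geq1$. Let $w$ be large, let $n=\lceil w^{3C}\rceil$, let $S$ be the set of vectors of Hamming weight $w$, and put $f=\abs{\sum_{\gamma\in S}\gamma}^2$. Then $\alpha=1/\abs{S}$ and $\widehat f(\gamma)/\norm{f}_1=\abs{(S+\gamma)\cap S}/\abs{S}$. So the set $\Delta$ of vectors of weight $6$ lies in $\Delta_\eta(f)$ for some $\eta\gg(w/n)^3$, and $\LL(\alpha\eta)\ll_Cw\log w$.

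For large $w$, each subspace $V=\spn{\Lambda_i}$ in the cover has dimension $d$ with $d+1\leq n^{1/2}$. It projects injectively onto some $d$ coordinates, so it contains at most $(d+1)^{2r}\leq n^r$ vectors of weight $2r$. For $0\leq r\leq 6$, each of these is the difference of $O(n^{6-r})$ pairs from $\Delta$. Hence $O(n^6)$ pairs from $\Delta$ are congruent modulo $V$, and the Cauchy--Schwarz inequality gives $\abs{\Delta\cap(V+X_i)}\ll n^3\abs{X_i}^{1/2}$. Since $\abs{\Delta}\gg n^6$, we obtain
\[n^3\ll\sum_i\abs{X_i}^{1/2}\ll_{\epsilon,C}(n/w)^3n^{3\epsilon}(w\log w)^{3/2}.\]
Letting $w\to\infty$ shows that $C\geq1/(6\epsilon)$. The value of $C(\epsilon)$ given by our proof is much larger, and we have not tried to optimise it.

\begin{thebibliography}{99}
\bibitem{BaKa} M. Bateman and N. H. Katz, \emph{New bounds on cap sets}, J. Amer. Math. Soc. 25 (2012), 585--613.
\bibitem{Bl} T. F. Bloom, \emph{A quantitative improvement for Roth's theorem on arithmetic progressions}, J. Lond. Math. Soc. (2) 93 (2016), 643--663.
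\bibitem{BlSi} T. F. Bloom and O. Sisask, \emph{Breaking the logarithmic barrier in Roth's theorem on arithmetic progressions}, arXiv:2007.03528.
\bibitem{Bo} A. Bonami, \emph{\'Etude des coefficients de Fourier des fonctions de $L^p(G)$}, Ann. Inst. Fourier 20 (1970), 335--402.
\bibitem{CaFr} G. Carenini and L. Franchi, \emph{A strengthening of Chang's lemma}, arXiv:2605.07916.
\bibitem{Ch} M.-C. Chang, \emph{A polynomial bound in Freiman's theorem}, Duke Math. J. 113 (2002), 399--419.
\bibitem{CoZa} A. Cohen and D. Zakharov, \emph{Moderate-doubling sets in $\bbf_2^n$ intersect subspaces}, arXiv:2512.19884.
\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, \emph{On a conjecture of Marton}, Ann. of Math. (2) 201 (2025), 515--549.
\bibitem{Gr} B. Green, \emph{Some constructions in the inverse spectral theory of cyclic groups}, Combin. Probab. Comput. 12 (2003), 127--138.
\bibitem{KaVe} V. A. Kaimanovich and A. M. Vershik, \emph{Random walks on discrete groups: boundary and entropy}, Ann. Probab. 11 (1983), 457--490.
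\bibitem{KeMe} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions}, Proc. 64th IEEE Symposium on Foundations of Computer Science (2023), 933--973.
\bibitem{Le} J. R. Lee, \emph{Covering the large spectrum and generalized Riesz products}, SIAM J. Discrete Math. 31 (2017), 562--572.
\bibitem{Pa} J. Park, \emph{Dimension-free exponential entropy quotients over $\bbf_2$}, arXiv:2610.38525.
\bibitem{Ra} R. Raghavan, \emph{Improved bounds for 3-progressions}, arXiv:2603.27045.
\bibitem{RaTa} P. Raghavendra and N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. 23rd ACM--SIAM Symposium on Discrete Algorithms (2012), 373--387.
\bibitem{Ru} W. Rudin, \emph{Trigonometric series with gaps}, J. Math. Mech. 9 (1960), 203--227.
\bibitem{Sh} I. D. Shkredov, \emph{On sets of large trigonometric sums}, Izv. Math. 72 (2008), 149--168.
\end{thebibliography}
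\end{document}
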